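\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\XX}{\mathcal X}
\newcommand{\CC}{\mathcal C}
\newcommand{\gk}{\mathfrak g}
\newcommand{\ak}{\mathfrak a}
\newcommand{\bk}{\mathfrak b}
\newcommand{\ck}{\mathfrak c}
\newcommand{\Jo}{J_{\mathrm{odd}}}
\newcommand{\Je}{J_{\mathrm{even}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\depth}{depth}
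\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\title{Generic free complexes and Kac--Moody groups over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Weyman constructed, in characteristic zero, a generic free resolution for each format of length three, and described its base ring through the Kac--Moody algebra of a graph $T_{p,q,r}$. We extend his theorem to every base ring and to complexes of every length. To a format we attach a comb-shaped graph. From the regular functions on its Kac--Moody group over $\ZZ$ we build a complex that is generic among the complexes acyclic in codimension two. In length three these are exactly the resolutions. The specializations to a given complex form a torsor under an explicit pro-unipotent defect group. A variant gives the generic perfect resolution for every format of length three. We also prove that the theorem becomes false for resolutions of length at least four: apart from degenerate formats, no generic resolution of such length has a defect group.
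\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the explicit construction of generic finite free complexes.

Consider a complex
\[
\FF:\quad 0\to F_n\xrightarrow{d_n}F_{n-1}\to\cdots\to F_1\xrightarrow{d_1}F_0
\]
of based free modules over a commutative ring. The sequence $(f_0,\dots,f_n)$ of their ranks is its \emph{format}. Write $f_i=r_i+r_{i+1}$ with $r_{n+1}=0$, and let $I_i$ be the ideal of $r_i\times r_i$ minors of $d_i$. Fix a class of complexes of this format, for instance the acyclic ones. A pair $(R,\FF)$ is \emph{generic} for the class if
\begin{itemize}
\item[a)] the complex $\FF$ over $R$ belongs to the class;
\item[b)] every complex $\GG$ in the class, over a ring $S$, equals $\FF\otimes_RS$ for some homomorphism $R\to S$.
\end{itemize}
A homomorphism as in b) is called a \emph{specialization} to $\GG$.

For resolutions of length two Hochster \cite{H75} found a generic pair over $\ZZ$ with unique specializations. Bruns \cite{Br84} proved that generic resolutions exist for all formats, by a process that does not identify the ring, and that uniqueness is impossible from length three on. In length three and characteristic zero, Weyman \cite{W89}, \cite[Theorem 9.1]{W18} identified a generic ring. It deforms to a multiplicity free module over the product of two general linear Lie algebras and the Kac--Moody algebra of $T_{r_1+1,r_2-1,r_3+1}$, and it is Noetherian when this graph is a Dynkin diagram. Guerrieri, Ni and Weyman \cite{GNW1,GNW2} work with an action of the Kac--Moody algebra on the ring itself. They parametrize the specializations by exponentials of Weyman's defect Lie algebra, and they classify the grade three perfect ideals of Dynkin format and the grade three licci ideals. These papers also assume characteristic zero. Weyman asks \cite[Remarks 12.4]{W18} for a geometric description of the generic ring and for a version for perfect complexes. He also asks whether the approach extends to greater length, perhaps with two Kac--Moody algebras attached to the odd and the even terms.

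We remove the hypothesis on the characteristic, for all formats, and take up these questions.

Call $\FF$ \emph{acyclic in codimension two} if $\depth I_i\ge\min(i,3)$ for all $i$. Every resolution has this property, and for $n=3$ it characterizes resolutions. Our starting point is that $T_{p,q,r}$ is the case $n=3$ of a comb-shaped graph $\Gamma$, with one string of $r_i-1$ nodes for each differential. The groups $\SL(F_i)$ with $i$ odd lie in one Levi subgroup of the Kac--Moody group of $\Gamma$, and those with $i>0$ even lie in another. The differentials are matrix coefficients between the two.

The main result, Theorem \ref{main}, gives for every format of every length an explicit pair $(\hat R,\hat\FF)$ over $\ZZ$ with the following properties.
\begin{itemize}
\item It is generic for the complexes that are acyclic in codimension two, over all commutative rings, and it stays generic after any base change.
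\item The specializations to a given complex are permuted simply transitively by an explicit pro-unipotent group, the \emph{defect group}.
\item The Kac--Moody algebras of $\Gamma$ and of a smaller comb $\Gamma'$ act on $\hat R$, and together with $\mathfrak{gl}(F_0)$ they act on $\hat R\otimes\QQ$ without multiplicities.
\end{itemize}
Theorem \ref{exact} is the corresponding statement for complexes that are exact in codimension two. For $n=3$ it says that the generic perfect resolution of any format, Dynkin or not, is defined over an integral form of the Kac--Peterson ring of strongly regular functions \cite{KP83}, with one invertible variable adjoined.

One would like the same theorem for resolutions of every length. Theorem \ref{nogo} disproves this. If $n\ge4$, $r_2\ge2$ and $r_3\ge3$, then no generic resolution has a defect group, unipotent or otherwise. We do not construct an explicit generic ring of any other kind for such resolutions.

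Weyman proves acyclicity with Bott's theorem and the parabolic BGG resolution, which are tools of characteristic zero. Our substitute is a depth estimate, Theorem \ref{depth}, derived from Lusztig's canonical basis. Complexes of length three made of matrix coefficients of simple complex groups are due to Ni and Weyman \cite{NW}; see \cite{GNW2} for Kac--Moody versions. The rings of Section 4 are modelled on \cite{KP83,Ka89}, and their filtration is the analogue of the Donkin--Koppinen filtration for reductive groups \cite[II.4.20]{J}.

Sections 2 and 3 contain background on resolutions and on Kac--Moody groups. Section 4 introduces the rings of regular functions, and Section 5 proves the depth estimate. Section 6 constructs the graph and the generic complex. The main result is proved in Section 7, and its failure for longer resolutions in Section 8. Section 9 gives examples.

\section{Background on finite free resolutions}

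Rings are commutative and need not be Noetherian. We fix a format with $n\ge2$, $r_0\ge0$ and $r_1,\dots,r_n\ge1$.

For a finitely generated ideal $I\subset S$, we write $H^q_I$ for the cohomology of the extended \v Cech complex on generators of $I$, and $\depth I$ for the least $q$ with $H^q_I(S)\ne0$. Koszul cohomology gives the same number, which is Northcott's true grade. It depends only on $\sqrt I$, it is monotone in $I$, and $\depth IJ=\min(\depth I,\depth J)$; see \cite[\S9.1]{BH}. Let $W=\Spec S\setminus V(I)$. Then $\depth I\ge2$ means $S=H^0(W,\OO_W)$, and $\depth I\ge3$ means that in addition $H^1(W,\OO_W)=0$. If $\bk\subset I$ is finitely generated of depth at least two, the spectral sequence $H^a_I(H^b_\bk(S))\Rightarrow H_I^{a+b}(S)$ shows that
\begin{equation}\label{inj}
H^2_I(S)\to H^2_\bk(S)\quad\text{is injective.}
\end{equation}

\begin{theorem}[Buchsbaum--Eisenbud, Northcott; {\cite[9.1.6]{BH}}]\label{BE}
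The complex $\FF$ is acyclic if and only if $\depth I_i\ge i$ for all $i$.
\end{theorem}

We call $\FF$ \emph{exact in codimension two} if $r_0=0$ and $\depth I_i\ge3$ for all $i$. Over a Noetherian ring, $\FF$ is acyclic (exact) in codimension two if and only if it is acyclic (exact) at each prime of depth at most two. For $n=3$ and $r_0=0$, exactness in codimension two means that $\FF$ is perfect, that is, $\FF$ and its dual are acyclic.

\begin{definition}
A \emph{defect group} of a generic pair $(R,\FF)$ is an affine group scheme $N$ over the base ring, acting on $\Spec R$ and fixing the entries of the $d_i$, with the following property. For each complex $\GG$ in the class, over a ring $S$, the group $N(S)$ acts simply transitively on the set of specializations to $\GG$.
\end{definition}

\begin{lemma}\label{base}
Let $R$ be flat over $\ZZ$ and let $I\subset R$ be finitely generated. If $I$ has depth at least $c$ in $R\otimes k$ for every field $k$, the same holds for every ring $k$.
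\end{lemma}

\begin{proof}
Let $C$ be the Koszul cochain complex on generators of $I$. By long exact sequences and direct limits, $H^q(C\otimes M)=0$ for $q<c$ if $M$ is a torsion group or a $\QQ$-vector space. For $M$ torsion-free use $0\to M\to M\otimes\QQ\to M\otimes\QQ/\ZZ\to0$. The general case follows from the sequence of the torsion subgroup.
\end{proof}

A group scheme is \emph{split pro-unipotent} if it is the limit of a tower $\cdots\to N_1\to N_0=1$ of affine group schemes whose maps are surjective on points in every ring and have kernels of the form $\GG_a^m$.

\begin{lemma}\label{torsor}
If $N$ is split pro-unipotent and $H^1(W,\OO_W)=0$, every Zariski $N$-torsor over $W$ has a section.
\end{lemma}

\begin{proof}
The torsor is the limit of the induced $N_h$-torsors. The liftings to level $h$ of a section at level $h-1$ form a torsor under $\OO_W^m$, so a lifting exists.
\end{proof}

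\section{Generalities on Kac--Moody groups}

\subsection{Unipotent and Levi subgroups}
In Sections 3--5, $\Gamma$ is any finite simple graph, with Cartan matrix $(a_{ij})$. Let $\Lambda$ be the free abelian group on symbols $\omega_j,\alpha_j$ ($j\in\Gamma$). Define coroots by $\langle\omega_i,\alpha_j^\vee\rangle=\delta_{ij}$ and $\langle\alpha_i,\alpha_j^\vee\rangle=a_{ij}$, and put $\lambda_j=\langle\lambda,\alpha_j^\vee\rangle$. Then
\[
\Lambda=P\oplus\Lambda_0,\qquad P=\bigoplus\ZZ\omega_j,\qquad\Lambda_0=\{\chi:\chi_j=0\text{ for all }j\}.
\]
We write $\mu\le\lambda$ if $\lambda-\mu$ is a sum of simple roots. Let $T$ be the split torus over $\ZZ$ with characters $t^\lambda$, $\lambda\in\Lambda$.

Let $\gk$ be the Kac--Moody algebra over $\QQ$ with Cartan subalgebra $\operatorname{Lie}T_\QQ$, and let $\gk(\Gamma)$ be its derived algebra. For dominant $\lambda$, $V(\lambda)$ is the irreducible module with highest weight vector $v_\lambda$. For $J\subset\Gamma$, $V_J(\lambda)\subset V(\lambda)$ is the sum of the weight spaces with weights in $\lambda-\sum_{j\in J}\mathbb N\alpha_j$. It is an irreducible $\gk(J)$-module. Restricted duals are denoted $V_J(\lambda)^\vee\subset V(\lambda)^\vee$.

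Let $\mathcal U$ be the Kostant--Tits integral form of $U(\gk)$, and $\mathcal U^+$ the subring generated by the divided powers $e_j^{(m)}$. The graded dual of $\mathcal U^+$ is the coordinate ring of Mathieu's group scheme $U^+$, which is normalized by $T$. For $J\subset\Gamma$ one has
\[
U^+=U_J^+\ltimes N_J^+,
\]
where $U_J^+$ corresponds to the positive roots supported on $J$ and $N^+_J$ to the others. The group $U_J^+$ is the group $U^+$ of the subgraph $J$. Both factors are split pro-unipotent, by the filtration by height. Their coordinate rings are polynomial rings with one variable for each root, counted with multiplicity. For these facts see \cite[\S\S2--3]{R} or \cite[\S8.5]{M}. Everything has a mirror image under the Chevalley anti-involution, denoted with a minus sign.

Suppose that $J$ is of finite type; this holds if $|J|\le2$. Let $L_J$ be the split reductive group over $\ZZ$ with torus $T$ and simple roots $\alpha_j$, $j\in J$. Its maximal unipotent subgroups are $U_J^\pm$, and it acts on $N_J^\pm$ by conjugation. Indeed, the graded dual of $\ZZ[N_J^\pm]$ is the intersection of $\mathcal U$ with the enveloping algebra of the corresponding nilradical, and this graded lattice is stable under the adjoint action of the divided powers for $J$.

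\subsection{The modules $\nabla(\lambda)$}
We use two known theorems.

\begin{theorem}[Lusztig; {\cite[14.2.3, 14.3.2, 33.1.3]{L}} at $v=1$]\label{lusztig}
The ring $\mathcal U^+$ has a homogeneous $\ZZ$-basis such that each right ideal $\sum_{m>c}e_j^{(m)}\mathcal U^+$ is spanned by a subset of the basis.
\end{theorem}

\begin{theorem}[Kempf, Cline--Parshall--Scott--van der Kallen; {\cite[II.4.5, II.4.13, II.B.4]{J}}]\label{finite}
Let $H^0(\lambda)$ denote the dual Weyl module of highest weight $\lambda$.
\begin{itemize}
\item[a)] Let $J$ be of finite type, and let $\lambda,\mu$ be dominant on $J$. Over a field $k$, the weight space $H^q(U_J^+,H^0(\lambda))_\mu$ is $k$ if $q=0$ and $\mu=\lambda$, and is zero otherwise.
\item[b)] Over $\ZZ$ one has $H^q(\SL_r,H^0(\lambda)\otimes H^0(\mu))=0$ for $q>0$.
\end{itemize}
\end{theorem}

Let $k$ be $\ZZ$ or a field, and let $K\subset\Gamma$. For $j\in K$ let $M_j(\lambda)\subset k[U_K^+]$ consist of the functions $\phi$ such that $\phi(\exp(ue_j)g)$ has degree at most $\lambda_j$ in $u$. Equivalently, $\phi$ kills all $e_j^{(m)}y$ with $m>\lambda_j$. Put
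\[
\nabla^+_K(\lambda)=\bigcap_{j\in K}M_j(\lambda).
\]
These are $TU_K^+$-modules, with $U_K^+$ acting by right translation and the constants in weight $\lambda$. By Theorem \ref{lusztig}, all $M_j(\lambda)$ are spanned by subsets of one basis, and the subsets do not depend on $k$.

Let $\lambda$ be dominant. Over $\QQ$, the presentation of integrable highest weight modules \cite[Corollary 10.4]{K} gives an isomorphism
\begin{equation}\label{weyl}
V_K(\lambda)\cong\nabla_K^+(\lambda),\qquad v\mapsto\bigl(g\mapsto\langle v_\lambda^*,gv\rangle\bigr).
\end{equation}
If $K$ is of finite type, restriction to $U_K^+$ embeds $H^0(\lambda)=\{h\in k[L_K]:h(tu^-l)=t^\lambda h(l)\}$ in $\nabla_K^+(\lambda)$. Over every field both have the dimension of $V_K(\lambda)$. So they are equal over every field and over $\ZZ$.

\begin{proposition}\label{vanish}
Let $k$ be a field, and let $\lambda,\mu$ be dominant on $K$. Then $H^q(U_K^+,\nabla_K^+(\lambda))_\mu=0$ for $q=1,2$.
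\end{proposition}

\begin{proof}
Write $M=k[U_K^+]$, $M_j=M_j(\lambda)$, $\nabla=\nabla_K^+(\lambda)$ and $h^q=H^q(U_K^+,-)_\mu$. For $J\subset K$ the module $\bigcap_{j\in J}M_j$ is induced from the $U_J^+$-module $\nabla_J^+(\lambda)$. This induction is exact, because $U_J^+$ has a normal complement. By Shapiro's lemma and Theorem \ref{finite}a), the inclusions of $M_j$ and of $M_i\cap M_j$ in $M$ induce isomorphisms on every $h^q$, and $h^q(M)=0$ for $q>0$. So every $h^q$ vanishes on $M/M_j$ and $M/(M_i\cap M_j)$, and therefore on $M/(M_i+M_j)$.

The sequence
\[
0\to M/\nabla\to\bigoplus_jM/M_j\xrightarrow{\ \partial\ }\bigoplus_{i<j}M/(M_i+M_j),
\]
in which $\partial$ takes differences, is exact, as one checks on each vector of the common basis. Left exactness gives $h^0(M/\nabla)=0$ and $h^0(\operatorname{im}\partial)=0$. The latter implies $h^1(M/\nabla)=0$. Hence $h^1(\nabla)=h^2(\nabla)=0$.
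\end{proof}

\section{The rings of regular functions}

For $J$ of finite type put
\[
\Omega_J=N_J^-\times L_J\times N_J^+,\qquad\OO_J=\ZZ[\Omega_J].
\]
We write points as products. The group $N_J^-L_J$ acts on the left, and $L_JN_J^+$ on the right. For $J\subset J'$, $\Omega_J$ is open in $\Omega_{J'}$ and dense in each fibre. So $\OO_{J'}\subset\OO_J$, and all these rings are saturated subgroups of
\[
\OO=\OO_\emptyset=\bigoplus_{\lambda\in\Lambda}\ZZ[U^-]\,t^\lambda\,\ZZ[U^+].
\]
A subscript $k$ denotes base change. A function $h$ has \emph{biweight} $(\lambda,\mu)$ if $h(tgt')=t^\lambda h(g)t'^\mu$. We call $\lambda$ its left weight and $\mu$ its right weight. In the summand indexed by $\lambda$, both weights are at most $\lambda$.

Put $p_j=t^{\omega_j}$. Let $s,u$ be the coordinates on $U_j^-,U_j^+$. The two-dimensional representation of $L_j$ of highest weight $\omega_j$ has matrix and determinant
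\begin{equation}\label{rankone}
\begin{pmatrix}p_j&b_j\\c_j&p_j'\end{pmatrix}=\begin{pmatrix}p_j&up_j\\sp_j&sup_j+t^{\omega_j-\alpha_j}\end{pmatrix},\qquad\delta_j=t^{2\omega_j-\alpha_j}.
\end{equation}
We have $\OO=\OO_j[p_j^{-1}]$, and $p_j$ is a unit of $\OO_J$ for $j\notin J$. We write $\dot s_j\in L_j(\ZZ)$ for the usual lift of the simple reflection.

Fix subsets $K^-,K^+\subset\Gamma$. Let $\OO^K=\ZZ[U^-_{K^-}\times T\times U^+_{K^+}]$ be the ring of invariants of $N^-_{K^-}\times N^+_{K^+}$ in $\OO$. For $k=\ZZ$ or a field define
\[
A_k=\OO_k^K\cap\bigcap_{j\in\Gamma}\OO_{j,k},\qquad A=A_\ZZ=A_\QQ\cap\OO.
\]
So $A$ consists of the invariant functions on the big cell that extend across the cells of codimension one. It is stable under $TU^-\times TU^+$.

A \emph{lower set} is a finite union $\pi$ of sets $\{\mu:\mu\le\lambda\}$. Let $A_{k,\pi}\subset A_k$ consist of the functions that involve $t^\lambda$ only for $\lambda\in\pi$.

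\begin{proposition}\label{structure}
Let $k$ be $\ZZ$ or a field.
\begin{itemize}
\item[a)] $A_k=A\otimes k$.
\item[b)] If $\lambda$ is maximal in $\pi$, the coefficient of $t^\lambda$ identifies $A_{k,\pi}/A_{k,\pi\setminus\{\lambda\}}$ with $\nabla^-_{K^-}(\lambda)\otimes\nabla^+_{K^+}(\lambda)$ if $\lambda$ is dominant, and with $0$ otherwise.
\item[c)] Matrix coefficients identify $A_\QQ$ with $\bigoplus V_{K^-}(\lambda)^\vee\otimes V_{K^+}(\lambda)$, summed over dominant $\lambda$, and $A_{\QQ,\pi}$ with the part where $\lambda\in\pi$.
\item[d)] If $J$ is of finite type, then $A_k[p_j^{-1}:j\notin J]=\OO_k^K\cap\OO_{J,k}$. The ring $A$ is stable under $L_J$ on the left if $J\subset K^-$, and on the right if $J\subset K^+$. Left actions commute with right actions.
\end{itemize}
\end{proposition}

\begin{proof}
The ring $k[L_j]$ is spanned by the products of a character with a monomial in $p_j,b_j,c_j,p'_j$ not divisible by $p_jp_j'$. By \eqref{rankone}, the highest terms of these products are distinct and have the form $s^au^bt^\nu$ with $0\le a,b\le\nu_j$. Suppose that $h\in\OO_{j,k}$ involves no $t^{\lambda+m\alpha_j}$ with $m>0$. It follows that the coefficient of $t^\lambda$ in $h$ has degree at most $\lambda_j$ in $s$ and in $u$, and is zero if $\lambda_j<0$. So the map in b) is well defined and injective.

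For $v\in V_{K^+}(\lambda)$ and $v^*\in V_{K^-}(\lambda)^\vee$, the function $\langle v^*,gv\rangle$ is regular on every $\Omega_{J,\QQ}$, because $L_JN_J^+$ acts locally finitely on $V(\lambda)$ and $N_J^-$ on $V(\lambda)^\vee$. This function lies in $A_\QQ$. Its highest term is $\langle v^*,u^-v_\lambda\rangle\,t^\lambda\,\langle v_\lambda^*,u^+v\rangle$. By \eqref{weyl}, this proves b) over $\QQ$.

Fix $\pi$ and a biweight $(\nu,\nu')$. Only finitely many $\lambda\in\pi$ satisfy $\lambda\ge\nu$, and they can be removed from $\pi$ one maximal element at a time. So the filtration in b) is finite on this biweight space, and c) follows. Let $\rho$ be the dimension of the biweight space in $A_{\QQ,\pi}$. For a field $k$, its dimension in $A_{k,\pi}$ is at most $\rho$, since the characters of the modules $\nabla$ do not depend on $k$. Over $\ZZ$ the biweight space is a saturated subgroup of $\OO$ of rank $\rho$, so its base change embeds in $A_{k,\pi}$. Equality therefore holds. This proves a), and b) over every field. Over $\ZZ$, the map in b) is, in each biweight, a map of finitely generated groups that is onto modulo every prime. So it is onto.

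By c), $A\subset\OO_{J,\QQ}\cap\OO=\OO_J$. With a), this gives one inclusion in d). Conversely, let $h\in\OO_k^K\cap\OO_{J,k}$. For large $m$ the function $h\prod_{j\notin J}p_j^m$ lies in every $\OO_{i,k}$, hence in $A_k$. The assertions about actions hold over $\QQ$ by c), and over $\ZZ$ by saturation.
\end{proof}

\begin{lemma}\label{two}
Let $k$ be a field. Each $p_j$ is a prime element of $A_k$. If a finitely generated ideal $\bk$ contains $\prod_{j\in Z}p_j$ and is contained in no $(p_j)$ with $j\in Z$, then $\depth\bk\ge2$.
\end{lemma}

\begin{proof}
Since $p_j$ is a unit of $\OO_{i,k}$ for $i\ne j$, the ring $A_k/(p_j)$ embeds in the domain $\OO_{j,k}/(p_j)$. The module $A_k/(\prod_{j\in Z}p_j)$ is filtered by the domains $A_k/(p_j)$, so $\bk$ kills no nonzero element of it.
\end{proof}

\section{The depth of Schubert ideals}

In this section $k$ is a field and we drop it from the notation. Put $U=U^-_{K^-}\times U^+_{K^+}$. Call $(\lambda,\mu)$ \emph{dominant} if $\lambda$ is dominant on $K^-$ and $\mu$ on $K^+$. Let $\HH^q_{\lambda,\mu}$ be the part of biweight $(\lambda,\mu)$ of the functor $H^q(U,-)$.

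\begin{proposition}\label{coh}
If $(\lambda,\mu)$ is dominant, then $\HH^1_{\lambda,\mu}(A)=\HH^2_{\lambda,\mu}(A)=0$, and $\HH^1_{\lambda,\mu}(A[p_x^{-1}]/A)=0$ for each node $x$.
\end{proposition}

\begin{proof}
Cohomology commutes with direct limits, so for the first claim it is enough to treat $A_\pi$. Remove from $\pi$ the finitely many elements $\ge\mu$, obtaining $\pi'$. The Hochschild complex of $A_{\pi'}$ has no vector of right weight $\mu$. The quotient $A_\pi/A_{\pi'}$ has a finite filtration with factors $\nabla^-_{K^-}(\nu)\otimes\nabla^+_{K^+}(\nu)$. Now apply Proposition \ref{vanish}, its mirror image and the K\"unneth formula.

We have $\HH^1_{\lambda,\mu}(p_x^{-m}A)\cong\HH^1_{\lambda+m\omega_x,\mu+m\omega_x}(A)=0$. Thus $\HH^1_{\lambda,\mu}(A[p_x^{-1}])=0$, and the long exact sequence gives the second claim.
\end{proof}

Let $x\in J\subset K^-$ with $J$ of finite type. The \emph{column ideal} $\ck_J(x)\subset A$ is generated by the images of the integral matrix coefficients $\langle v^*,gv_{\omega_x}\rangle$ with $v^*\in V_J(\omega_x)^\vee$. On $\Omega_J$ these functions depend only on the factor $L_J$. The ideal contains $\ck_{\{x\}}(x)=(p_x,c_x)$. It is stable under $N_J^-L_J$ on the left. On the right it is stable under $TU^+$, and under $L_j$ for $j\in K^+\setminus\{x\}$. The \emph{row ideal}, for $x\in J\subset K^+$, is its mirror image.

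\begin{theorem}\label{depth}
Suppose that $J$ contains all neighbours of $x$. Then $\depth\ck_J(x)\ge2$. If moreover $x\in K^+$, then $\depth\ck_J(x)\ge3$. The mirror statement holds for row ideals.
\end{theorem}

\begin{proof}
Put $I=\ck_J(x)$. By Lemma \ref{two} the ideal $(p_x,c_x)$ has depth at least two, and so has $I$.

Assume that $x\in K^+$ and $H^2_I(A)\ne0$. By flat base change, local cohomology with respect to a finitely generated ideal is a rational module for any group scheme that preserves the ideal. As $U$ is pro-unipotent, $H_I^2(A)$ contains a $U$-invariant $\xi\ne0$ of some biweight $(\lambda,\mu)$.

\emph{Step 1: $(\lambda,\mu)$ is dominant.} Fix $j\in K^-$ acting on the left, or $j\in K^+$ acting on the right. It is enough to find a finitely generated $L_j$-stable ideal $\bk\subset I$ of depth at least two. Indeed, by \eqref{inj}, $\xi$ is then a highest weight vector in the rational $L_j$-module $H^2_\bk(A)$.

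On the left, take $\bk=I$ if $j\in J$. If $j\notin J$, then $j$ is not adjacent to $x$, and we take $\bk=\ck_{\{x,j\}}(x)=(p_x,c_x)$.

On the right, take $\bk=I$ if $j\ne x$. For $j=x$, note that $b_x,p_x'\in A$ because $x\in K^-\cap K^+$. Hence $\delta_x=p_xp_x'-c_xb_x\in I$. Up to a unit, $\delta_x$ is the product of the $p_y$ over the neighbours $y$ of $x$. Since $\delta_x/p_y$ is a character of $L_y$, the left translate of $\delta_x$ by $\dot s_y$ is $\pm c_y\delta_x/p_y$. This element lies in $I$ and is not divisible by $p_y$. Let $\bk$ be generated by $\delta_x$ and these translates. Its generators are right $L_x$-semi-invariants, and its depth is at least two by Lemma \ref{two}.

\emph{Step 2: lifting $\xi$.} Let $W=\Spec A\setminus V(I)$ and $Q=A[p_x^{-1}]/A$. The affine open set $D(p_x)$ lies in $W$. So cohomology on $W$ gives an equivariant exact sequence
\[
0\to Q\to H^0(W,\widetilde Q)\to H^2_I(A)\to0.
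\]
By Step 1 and Proposition \ref{coh}, $\xi$ lifts to a $U$-invariant $\eta\in H^0(W,\widetilde Q)$ of biweight $(\lambda,\mu)$.

\emph{Step 3: a contradiction in rank one.} Let $\sigma=\prod_{j\ne x}p_j$. It is a nonzerodivisor on $Q$ by Lemma \ref{two}, and $D(\sigma)\subset D(\delta_x)\subset W$. With Proposition \ref{structure}d) we get embeddings
\[
H^0(W,\widetilde Q)\subset Q[\sigma^{-1}]\subset\OO/\OO_x.
\]
Represent $\eta$ by $h/p_x^m$ with $m\ge1$ and $h\in\OO_x\setminus p_x\OO_x$. The restriction $\bar h$ of $h$ to the divisor $p_x=0$ of $\Omega_x$ is nonzero. It is invariant under $U^-\times U^+$ and has biweight $(\lambda+m\omega_x,\mu+m\omega_x)$. The divisor is $N_x^-\times T\dot s_xU_x^+\times N_x^+$, so $\bar h(\dot s_x)\ne0$. The identity $\alpha_x^\vee(z)\,\dot s_x\,\alpha_x^\vee(z)=\dot s_x$ now forces
\[
\lambda_x+\mu_x+2m=0.
\]
This is impossible, because $\lambda_x,\mu_x\ge0$ by Step 1.
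\end{proof}

\section{The graph of a format and the generic complex}

\subsection{The graph}
For $1\le i\le n$ let $Y_i$ be a path with nodes $y_{i,1},\dots,y_{i,r_i-1}$; it is empty if $r_i=1$. Add nodes $x_1,\dots,x_{n-1}$, and join $x_i$ to the last nodes of $Y_i$ and $Y_{i+1}$, when these exist. From now on $\Gamma$ is the resulting graph. For $n=4$ it is
\[
\setlength{\arraycolsep}{2pt}
\begin{array}{ccccccc}
y_{1,1}-\cdots-y_{1,r_1-1}&-\,x_1\,-&y_{2,r_2-1}&-\,x_2\,-&y_{3,r_3-1}&-\,x_3\,-&y_{4,r_4-1}-\cdots-y_{4,1}\\
&&|&&|&&\\
&&\vdots&&\vdots&&\\
&&y_{2,1}&&y_{3,1}&&
\end{array}
\]
For $n=3$ and $r_2\ge2$ it is $T_{r_1+1,r_2-1,r_3+1}$. Let $\Gamma'$ be obtained from $\Gamma$ by deleting $Y_1$ and $x_1$.

Symbols that do not exist, such as $x_0$, $x_n$ or $Y_0$, are omitted from all formulas. For $0\le i\le n$ let $C_i$ be the path $Y_i\cup\{x_i\}\cup Y_{i+1}$. Put
\[
\Jo=\bigcup_{i\text{ odd}}C_i,\qquad\Je=\bigcup_{i\text{ even}}C_i,\qquad J_0=\Jo\cap\Je=\bigcup_iY_i.
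\]
In each of these unions, distinct paths are not adjacent.

Let $E_i=\ZZ^{r_i}$ and $F_i=E_i\oplus E_{i+1}$ for $1\le i\le n$. Until Definition \ref{def}, $F_0$ stands for $E_1$. Order the basis of $F_i$ by listing the summand of even index first, and then the summand of odd index in reverse order. Read $C_i$ in the same direction, and identify the derived group of $L_{C_i}$ with $\SL(F_i)$ through the usual elementary matrices. Then $y_{i,m}$ acts on the basis vectors $m$ and $m+1$ of $E_i$, in the same way in $F_{i-1}$ and in $F_i$.

\subsection{The complex}
Assume that $\Jo\subset K^-$ and $\Je\subset K^+$. Let $\varpi_i=\omega_{y_{i,1}}$ if $r_i\ge2$, and $\varpi_i=\omega_{x_{i-1}}+\omega_{x_i}$ if $r_i=1$. The subspaces $V_{C_i}(\varpi_i)$ and $V_{C_{i-1}}(\varpi_i)$ of $V(\varpi_i)$ are $F_i\otimes\QQ$ and $F_{i-1}\otimes\QQ$ for $i$ even, and their duals for $i$ odd. They meet in $V_{Y_i}(\varpi_i)$, which is $E_i\otimes\QQ$ or its dual. We normalize the two identifications so that they agree there.

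In some order, the two subspaces are $V_{\Je}(\varpi_i)$ and $V_{\Jo}(\varpi_i)$. The functions $\langle v^*,gv\rangle$ form a matrix
\[
D_i:V_{\Je}(\varpi_i)\longrightarrow V_{\Jo}(\varpi_i)
\]
over $A_\QQ$. Define $d'_i:F_i\to F_{i-1}$ to be $D_i$ for $i$ even and the transpose of $D_i$ for $i$ odd. The entries are invariant under $N^-_{\Jo}\times N^+_{\Je}$. Left translation by $\SL(F_i)$ for $i$ odd, and right translation by $\SL(F_i)$ for $i$ even, act on the maps $d'$ as changes of basis in $F_i$.

We compute these maps on $\Omega_{J_0}$. A point of it is uniquely a product $n^-z^-l\,z^+n^+$ with $n^-\in N^-_{\Jo}$, $l\in L_{J_0}$, $n^+\in N^+_{\Je}$ and
\[
z^-=\prod_{i\text{ odd}}(1+Z_i),\qquad z^+=\prod_{i\text{ even}}(1-Z_i),\qquad Z_i\in\Hom(E_{i+1},E_i)\subset\operatorname{End}F_i.
\]
Let $g_i$ be the matrix of $l$ on $V_{Y_i}(\varpi_i)$, transposed if $i$ is odd. The other weights of $V_{\Je}(\varpi_i)$ involve a simple root outside $\Jo$. So after applying $z^+$, only the component in $V_{Y_i}(\varpi_i)$ contributes to $D_i$. For either parity we obtain
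\begin{equation}\label{formula}
d_i'=\begin{pmatrix}Z_{i-1}\\1\end{pmatrix}g_i\begin{pmatrix}1&-Z_i\end{pmatrix}:\ E_i\oplus E_{i+1}\longrightarrow E_{i-1}\oplus E_i.
\end{equation}
In particular the entries are integral, hence lie in $A$, and $d_i'd'_{i+1}=0$.

We now remove the auxiliary part of the torus. Put
\[
B=A/(t^\chi-1:\chi\in\Lambda_0).
\]
The functions with left weight in $P$ span a subring of $A$ that maps isomorphically onto $B$, and $A=B[\Lambda_0]$. Hence an ideal generated by left weight vectors has the same depth in $A\otimes k$ and in $B\otimes k$. The actions of $U^\pm$ and of the derived Levi subgroups descend to $B$.

The character $\det g_i$ has label $1$ at $x_{i-1}$ and $x_i$, and label $0$ elsewhere. So in $B$
\begin{equation}\label{det}
\det g_i=p_{x_{i-1}}p_{x_i}.
\end{equation}
The common kernel of $\Lambda_0$ in $L_{J_0}$ is an extension of the torus with coordinates $p_{x_1},\dots,p_{x_{n-1}}$ by $\prod\SL(E_i)$. By \eqref{det} it is isomorphic, as a scheme, to
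\begin{equation}\label{levi}
\Bigl\{(g_1,\dots,g_n)\in\prod\GL(E_i):\ \prod(\det g_i)^{(-1)^i}=1\Bigr\}.
\end{equation}

For $1\le i<n$ let $\ak_i$ be the column ideal of $(C_i,x_i)$ if $i$ is odd, and the row ideal if $i$ is even. The module $V_{C_i}(\omega_{x_i})$ is an exterior power of $F_i$. Thus $\ak_i$ is generated by the products of $p_{x_i}$ with the minors of $Z_i$ of all sizes, including the empty minor. These generators are the Buchsbaum--Eisenbud multipliers. They are invariant under $N^-_{\Jo}\times N^+_{\Je}$ and under $\SL(F_j)$ for $j\ne i$. The signed permutation matrices in $\SL(F_i)$ permute them transitively, up to sign. By \eqref{formula} and \eqref{det}, the $r_i\times r_i$ minors of $d_i'$ over $B$ are, up to sign, the products of the generators of $\ak_{i-1}$ and $\ak_i$. So
\begin{equation}\label{ideals}
I_{r_i}(d_i')=\ak_{i-1}\ak_i,\qquad\text{where }\ak_0=\ak_n=(1).
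\end{equation}

\begin{definition}\label{def}
Let now $F_0=\ZZ^{f_0}$. We consider two cases.
\begin{itemize}
\item[(A)] Take $K^-=\Gamma$ and $K^+=\Gamma\setminus\{x_1\}=Y_1\sqcup\Gamma'$. Let $\Phi:E_1\to F_0$ be a matrix of indeterminates, and put
\[
\hat R=\bigl(B\otimes\ZZ[\Phi]\bigr)^{\SL(E_1)},
\]
where $\SL(E_1)$ acts by right translation on both factors.
\item[(E)] Assume that $r_0=0$, and take $K^-=K^+=\Gamma$. Put $\hat R=B[\tau^{\pm1}]$ and $\Phi=\operatorname{diag}(\tau,1,\dots,1)$.
\end{itemize}
In both cases $\hat\FF$ is the complex over $\hat R$ with $d_1=\Phi d_1'$ and $d_i=d_i'$ for $i\ge2$, and
\[
N=N^-_{\Jo}\times N',\qquad N'=N^+_{\Je}\cap U^+_{K^+}.
\]
\end{definition}

The group $N$ is split pro-unipotent. In case (A), $N'$ lies in $U^+_{\Gamma'}$, so its action commutes with that of $\SL(E_1)$. Thus $N$ acts on $\hat R$ in both cases. The entries of the $d_i$ and the generators of the $\ak_i$ lie in $\hat R^N$.

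\subsection{Depth and local structure}

\begin{proposition}\label{acyclic}
For every ring $k$, the complex $\hat\FF\otimes k$ is acyclic in codimension two in case (A), and exact in codimension two in case (E). If $k$ is a field, $\hat R\otimes k$ is a domain.
\end{proposition}

\begin{proof}
The ring $\hat R$ is a subgroup of a free abelian group, so by Lemma \ref{base} we may assume that $k$ is a field. The ring $B\otimes k$ is a domain. By Theorem \ref{depth}, each $\ak_i$ has depth at least three in it, except that in case (A) the ideal $\ak_1$ has depth at least two. In case (E) we conclude by \eqref{ideals}.

In case (A) put $D=B\otimes\ZZ[\Phi]$. We have $\nabla^+_{K^+}(\lambda)=\nabla^+_{Y_1}(\lambda)\otimes\nabla^+_{\Gamma'}(\lambda)$. By Proposition \ref{structure}b) and c), each left weight space of $A_{\ZZ,\pi}$ has a finite filtration by $\SL(E_1)$-modules whose factors are direct sums of dual Weyl modules. So has each graded piece of $\ZZ[\Phi]$, by the Cauchy filtration \cite{ABW}. Theorem \ref{finite}b) gives $H^q(\SL(E_1),D)=0$ for $q>0$.

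The Hochschild complex of $D$, augmented by $\hat R$, is thus an exact complex of torsion-free groups. It remains exact after tensoring with $k$. So $\hat R\otimes k$ is the ring of invariants of the domain $D\otimes k$, and $D\otimes k$ has no higher cohomology. Consequently the Koszul cochain complex of $\ak_i$ over $\hat R\otimes k$ computes the hypercohomology of $\SL(E_1)$ with values in the Koszul complex over $D\otimes k$. The depth bounds for the $\ak_i$ therefore pass to $\hat R\otimes k$. By \eqref{ideals}, $\depth I_i\ge\min(i,3)$ for $i\ge2$. Finally $I_1\ne0$ by \eqref{formula}, so $\depth I_1\ge1$.
\end{proof}

Let $\CC$ be the affine scheme of all complexes of the given format. We have morphisms
\[
\XX=\Spec\hat R\longrightarrow\bar\XX=\Spec\hat R^N\longrightarrow\CC.
\]
In case (A) put $I'=I_3\cdots I_n$ and $I''=I_2\cdots I_n$. In case (E) put $I'=I''=I_1\cdots I_n$.

\begin{proposition}\label{local}
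\leavevmode
\begin{itemize}
\item[a)] Outside $V(I')$, the morphism $\XX\to\bar\XX$ is a Zariski $N$-torsor.
\item[b)] Outside $V(I'')$, the morphism $\bar\XX\to\CC$ is an isomorphism.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\Sigma$ be the group of signed permutation matrices in $\prod_{i=1}^{n-1}\SL(F_i)$. It acts on $\XX$ and normalizes the action of $N$. Both morphisms are $\Sigma$-equivariant.

a) In case (A) let $J=J_0\cup\{x_1\}$, and in case (E) let $J=J_0$. Put $\sigma=\prod_{j\notin J}p_j$. By \eqref{ideals}, the $\Sigma$-translates of $D(\sigma)$ cover $\bar\XX\setminus V(I')$. It is enough to find an $N$-equivariant morphism $\Spec\hat R[\sigma^{-1}]\to N$, since this identifies the source with the product of $N$ and the fibre over the identity.

On the big cell such a morphism is given by the projections
\[
U^-=N^-_{\Jo}U^-_{\Jo}\to N^-_{\Jo},\qquad U^+\to U^+_{K^+}=U^+_{\Je}N'\to N'.
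\]
As $J\subset\Jo$, the first is invariant under right multiplication by $U_J^-$. As $J\cap K^+\subset\Je$, the second is invariant under left multiplication by $U_J^+$. So their coordinates are functions on $N_J^-$ and $N_J^+$, and lie in $\OO^K\cap\OO_J=A[\sigma^{-1}]$. In case (A) they are invariant under $\SL(E_1)$. Indeed, right translation by $\SL(E_1)$ does not move the factor $N_J^-$. It conjugates $N_J^+$, and acts trivially on the quotient $N_J^+\cap U^+_{\Gamma'}$ through which the second projection factors.

b) Let $\CC^0\subset\CC$ be the open set where the block $E_i\to E_i$ of $d_i$ is invertible for $i\ge2$, and in case (E) also for $i=1$. Solving $d_id_{i+1}=0$ downwards from $i=n-1$ shows that a point of $\CC^0$ is uniquely given by \eqref{formula} for $i\ge2$ and by $d_1=\Psi\,(1\ \ {-Z_1})$. Here the $Z_i$ are arbitrary, and $g_2,\dots,g_n$ are arbitrary invertible matrices. The matrix $\Psi:E_1\to F_0$ is arbitrary in case (A) and invertible in case (E).

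By \eqref{det}, the preimage of $\CC^0$ in $\bar\XX$ is $D(\sigma_0)$, where $\sigma_0=p_{x_1}\cdots p_{x_{n-1}}$. By Proposition \ref{structure}d), $\Spec B[\sigma_0^{-1}]$ is the product of $N$, the space of the $Z_i$, and the scheme \eqref{levi}. In \eqref{levi}, the matrices $g_2,\dots,g_n$ are free and determine $\det g_1$. In case (E), the pair $(\tau,g_1)$ is therefore equivalent to $\Psi=\Phi g_1$. In case (A), $s\in\SL(E_1)$ acts by $(\Phi,g_1)\mapsto(\Phi s,s^{-1}g_1)$, with quotient map $\Psi=\Phi g_1$. So $D(\sigma_0)\to\CC^0$ is an isomorphism.

It remains to see that the $\Sigma$-translates of $\CC^0$ cover $\CC\setminus V(I'')$. Take a point of this set over a field. For each factor $I_i$ of $I''$, the map $d_i$ has rank $r_i$ and kernel $\operatorname{im}d_{i+1}$. After permuting the bases, $E_i$ is complementary to $\operatorname{im}d_{i+1}$ in $F_i$ for all $i\ge1$. Then the point lies in $\CC^0$.
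\end{proof}

\section{Main result}

Let $P_+$ be the set of dominant weights in $P$. For $\lambda\in P_+$ and $c\ge0$, let $\gamma(\lambda,c)$ be the partition $(\gamma_1,\dots,\gamma_{r_1})$ with $\gamma_{r_1}=c$ and $\gamma_m-\gamma_{m+1}=\lambda_{y_{1,m}}$.

\begin{theorem}\label{main}
Fix any format of any length $n\ge2$. Let $\hat R$, $\hat\FF$ and $N$ be as in case (A) of Definition \ref{def}.
\begin{itemize}
\item[a)] For every commutative ring $k$, the pair $(\hat R\otimes k,\hat\FF\otimes k)$ is generic for the complexes over $k$-algebras that are acyclic in codimension two, and $N$ is a defect group for it. In particular, for $n=3$ it is a generic free resolution.
\item[b)] The ring $\hat R$ is free over $\ZZ$, and $\hat R\otimes k$ is a domain for every field $k$.
\item[c)] The Lie algebra $\gk(\Gamma)\times\gk(\Gamma')\times\mathfrak{gl}(F_0)$ acts on $\hat R\otimes\QQ$ by derivations, and the divided powers of the Chevalley generators preserve $\hat R$. The action is multiplicity free:
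\[
\hat R\otimes\QQ=\bigoplus_{\lambda\in P_+}\ \bigoplus_{c\ge0}V(\lambda)^\vee\otimes V_{\Gamma'}(\lambda)\otimes S_{\gamma(\lambda,c)}F_0^*.
\]
\item[d)] If $\Gamma$ is of finite type, $\hat R$ is finitely generated over $\ZZ$. Otherwise it is not Noetherian.
\end{itemize}
\end{theorem}

\begin{proof}
a) The complex belongs to the class by Proposition \ref{acyclic}. Homomorphisms of $k$-algebras $\hat R\otimes k\to S$ are the same as ring homomorphisms $\hat R\to S$, so for the rest we may take $k=\ZZ$.

Let $\GG$ be a complex in the class, over a ring $S$. Let $W'$ and $W''$ be the complements of $V(I')$ and $V(I'')$ in $\Spec S$. In $S$ we have $\depth I''\ge2$ and $\depth I'\ge3$.

By Proposition \ref{local}b), the morphism $W''\to\CC$ defined by $\GG$ lifts uniquely to $\bar\XX$. Since $\bar\XX$ is affine and $H^0(W'',\OO_{W''})=S$, the morphism $\Spec S\to\CC$ also has a unique lifting $\psi:\Spec S\to\bar\XX$. The specializations to $\GG$ are therefore the liftings of $\psi$ to $\XX$.

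Since $\XX$ is affine and $H^0(W',\OO_{W'})=S$, these liftings correspond bijectively to the sections of $W'\times_{\bar\XX}\XX\to W'$. This is an $N$-torsor by Proposition \ref{local}a). It has a section by Lemma \ref{torsor}, because $H^1(W',\OO_{W'})=0$. Its sections are permuted simply transitively by $N(W')=N(S)$.

b) This was shown in Proposition \ref{acyclic} and its proof.

c) By Proposition \ref{structure}d), the groups $\SL_2$ of the nodes of $\Gamma$ act on $B$ on the left, and those of $\Gamma'$ on the right. They act by ring automorphisms and commute with the right action of $\SL(E_1)$. By Proposition \ref{structure}c),
\[
B\otimes\QQ=\bigoplus_{\lambda\in P_+}V(\lambda)^\vee\otimes V_{\Gamma'}(\lambda)\otimes V_{Y_1}(\lambda).
\]
We also have $\QQ[\Phi]=\bigoplus_\gamma S_\gamma E_1\otimes S_\gamma F_0^*$. The module $S_\gamma E_1$ is dual to $V_{Y_1}(\lambda)$ exactly when $\gamma=\gamma(\lambda,c)$ for some $c$. Taking invariants gives the formula.

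d) In finite type, the multiplication maps $\nabla(\lambda)\otimes\nabla(\mu)\to\nabla(\lambda+\mu)$ are surjective over every field \cite[II.14.20]{J}, hence over $\ZZ$. By Proposition \ref{structure}b), $A$ is generated by the $t^\chi$ with $\chi\in\Lambda_0$ and by liftings of bases of the factors with $\lambda=\omega_j$. Thus $B$ is finitely generated. The invariants of $\SL(E_1)$ in a finitely generated $\ZZ$-algebra are finitely generated \cite{S77}, so $\hat R$ is too.

If $\Gamma$ is not of finite type, $N^-_{\Jo}$ has infinite dimension. By the proof of Proposition \ref{local}a), a nonzero localization of $\hat R$ is then a polynomial ring in infinitely many variables over a subring.
\end{proof}

\begin{theorem}\label{exact}
Fix any format with $r_0=0$. Let $\hat R$, $\hat\FF$ and $N=N^-_{\Jo}\times N^+_{\Je}$ be as in case (E). For every commutative ring $k$, the pair $(\hat R\otimes k,\hat\FF\otimes k)$ is generic for the complexes over $k$-algebras that are exact in codimension two, with defect group $N$. For $n=3$ it is a generic perfect resolution. As a module over $\gk(\Gamma)\times\gk(\Gamma)$,
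\[
\hat R\otimes\QQ=\QQ[\tau^{\pm1}]\otimes\bigoplus_{\lambda\in P_+}V(\lambda)^\vee\otimes V(\lambda).
\]
\end{theorem}

\begin{proof}
For such complexes $I'=I''$ has depth at least three, so the proof of Theorem \ref{main}a) applies unchanged. The decomposition follows from Proposition \ref{structure}c).
\end{proof}

\begin{remark}
For $n=3$ we have $\gk(\Gamma')=\mathfrak{sl}(F_2)$, and in case (A) the group $N'$ is trivial. The formula in Theorem \ref{main}c) is then that of \cite[Proposition 9.3]{W18}, and $N$ is an integral form of the group of the defect Lie algebra. For general $n$, $\gk(\Gamma)$ contains the $\mathfrak{sl}(F_i)$ with $i$ odd, and $\gk(\Gamma')$ contains those with $i>0$ even. This is the pattern suggested in \cite[Remarks 12.4]{W18}, as is the appearance of two defect algebras in Theorem \ref{exact}.
\end{remark}

\section{Resolutions of length at least four}

Theorem \ref{main} applies to every resolution, and so gives structure maps for resolutions of any length. We now show that no other choice of ring and group can make part a) true for the class of resolutions when $n\ge4$. The inequalities below exclude only degenerate formats. By the Evans--Griffith syzygy theorem \cite[\S9.5]{BH}, they hold for every minimal resolution of length at least four over a Noetherian local ring containing a field.

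\begin{theorem}\label{nogo}
Let $n\ge4$, $r_2\ge2$ and $r_3\ge3$, and let $k$ be a nonzero ring. Let $\FF$ be an acyclic complex of this format over a $k$-algebra $R$, which specializes to every resolution of this format over a Noetherian $k$-algebra. Then $(R,\FF)$ has no defect group, even if simple transitivity is required only over Noetherian $k$-algebras.
\end{theorem}

\begin{proof}
Choose a field $\kappa$ over $k$. Put
\[
S=\kappa[x,y,z,w],\qquad S'=S[\epsilon]/(\epsilon^2,\epsilon w)=S\oplus\epsilon\,S/(w),\qquad v=xz+yw.
\]
Direct multiplication shows that the matrices
\begin{gather*}
d_1=\begin{pmatrix}x^2&y^2&v\end{pmatrix},\qquad
d_2=\begin{pmatrix}y^2-\epsilon z&v&0&yz&z^2\\-x^2&0&v&xw&-w^2\\\epsilon x&-x^2&-y^2&-xy&yw-xz\end{pmatrix},\\
d_3=\begin{pmatrix}w&-z&0&0\\-y&0&-z&0\\0&-x&0&w\\x&y&w&-z\\0&-\epsilon&x&y\end{pmatrix},\qquad
d_4=\begin{pmatrix}z\\w\\-y\\x\end{pmatrix}
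\end{gather*}
form a complex over $S'$, with ranks $(1,2,3,1)$. Modulo $\epsilon$ we have $x^2\in I_1$, $x^4,y^4\in I_2$, $x^3,y^3,z^3\in I_3$ and $I_4=(x,y,z,w)$. Add a split exact complex and a free module in degree zero to obtain a complex $\GG'$ of the given format. The sequence $x,y,z$ is regular on $S'$. By Theorem \ref{BE}, $\GG=\GG'\otimes_{S'}S$ is acyclic, and so is $\GG'$ over $S'_a$ for each $a\in\{x,y,z,w\}$.

Suppose that $N$ is a defect group. Choose specializations $\psi:R\to S$ to $\GG$ and $\psi_a:R\to S'_a$ to $\GG'$. After acting by an element of $N(S_a)\subset N(S'_a)$, we may assume that $\psi_a\equiv\psi$ modulo $\epsilon$. Over $S'_{ab}$ write $\psi_a=n_{ab}\psi_b$. By simple transitivity, the $n_{ab}$ form a cocycle with values in
\[
\ker\bigl(N(S'_{ab})\to N(S_{ab})\bigr)=\Hom_\kappa\bigl(\omega_N,(S/(w))_{ab}\bigr),
\]
where $\omega_N$ is the cotangent space of $N_\kappa$ at the identity. The first \v Cech cohomology of $S/(w)$ for this cover is $H^2_{(x,y,z)}(\kappa[x,y,z])=0$, and $\Hom_\kappa(\omega_N,-)$ is exact. So the cocycle is a coboundary, and we can modify the $\psi_a$ so that they agree on overlaps. Since $(x,y,z,w)$ has depth at least two in $S'$, they glue to a specialization $\psi':R\to S'$ to $\GG'$.

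Let $\mathfrak m=(x,y,z,w,\epsilon)$ and $\mathfrak p=\psi'^{-1}(\mathfrak m)$. Over $R_{\mathfrak p}$, the complex $\FF$ is the sum of a split exact complex and a minimal acyclic complex. Comparison with $\GG'\otimes S'/\mathfrak m$ shows that the minimal complex ends in
\[
0\to R_{\mathfrak p}\to R_{\mathfrak p}^4\to R_{\mathfrak p}^5
\]
in degrees $4,3,2$. By Theorem \ref{BE}, the four entries of the first map generate an ideal of depth four, so their Koszul complex is acyclic. Each row of the second map is therefore a combination of Koszul relations, and its entries lie in that ideal. In terms of ideals of minors of $\FF$, this says that
\[
I_{r_3-2}(d_3)\subset I_{r_4}(d_4)\quad\text{in }R_{\mathfrak p}.
\]
Applying $\psi'$ gives $\epsilon\in(x,y,z,w)S'_{\mathfrak m}$, which is false.
\end{proof}

\section{Examples}

\begin{example}
For $n=2$ the graph $\Gamma$ is the path $C_1$, and the group $N$ in Theorem \ref{main} is trivial. So $\hat R$ is Hochster's universal ring.
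\end{example}

\begin{example}
For the format $(1,3,3,1)$ the graph is $A_3$, and $\SL(E_1)$ is trivial. In case (A), $B$ is the ring of functions on the quotient of $\SL_4$ by the unipotent radical of an end node. This quotient is the space of $3\times4$ matrices of rank three. So $\hat R$ is a polynomial ring over $\ZZ$ in $13$ variables, in agreement with \cite[Theorem 11.2]{W18}.
\end{example}

\begin{example}
For the format $(1,6,8,3)$ the graph is the affine diagram $\widetilde E_7$. Theorem \ref{exact} gives one perfect resolution, over the integral ring of strongly regular functions of $\widetilde E_7$ with $\tau^{\pm1}$ adjoined, that specializes to all perfect resolutions of this format in all characteristics. Among them is the resolution of $(x,y,z)^2$. This ideal is neither licci nor of Dynkin format, so it lies outside the classifications of \cite{GNW1,GNW2}.
\end{example}

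\begin{example}
For the Koszul format $(1,4,6,4,1)$ we have $\Gamma=\widetilde D_6$ and $\Gamma'=D_6$. Every resolution of this format has structure maps indexed by the modules $V(\lambda)^\vee\otimes V_{\Gamma'}(\lambda)$, unique up to the action of $N$. By Theorem \ref{nogo}, the complex $\hat\FF$ is not itself acyclic.
\end{example}

We leave open the explicit description of a generic ring for resolutions of length at least four. Any such ring is an $\hat R$-algebra by Theorem \ref{main}. By Theorem \ref{nogo}, outside the degenerate formats, a group scheme that permutes its specializations transitively must have nontrivial stabilizers.

\end{document}
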